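\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sqf}{\sideset{}{^\flat}\sum}
\newcommand{\freeprod}{\mathop{\mbox{\Large$\ast$}}\limits}

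\title{\bf\boldmath Cohomological dimension two without the primes above $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\footnotesize{\sc Abstract}: We replace the assumption `$S$ contains all primes dividing $2$' in Schmidt's theorem on the Galois group $G_S(2)$ by a lower bound for the number of primes in $S$. For example, given a number field, every set of at least $x^{1/2+\varepsilon}$ finite primes of norm at most $x$ yields a group of cohomological dimension $2$, once $x$ is large. An explicit cubic field shows that $1/2$ cannot be replaced by a number less than $1/3$.\par}

\section{Introduction}

Much of our knowledge of $p$-extensions of number fields rests on the cyclotomic $\Z_p$-extension. This tool is lost as soon as ramification is forbidden at a prime dividing $p$.

Let $k$ be a number field with $r_2$ complex primes and let $S$ be a set of primes of $k$. We write $k_S$ for the maximal extension of $k$ unramified outside $S$, $k_S(p)$ for its maximal $p$-subextension, and $G_S$, $G_S(p)$ for their Galois groups over $k$. Real primes outside $S$ are required to stay real. Suppose that $S$ contains the set $S_2$ of primes dividing $2$. Then Schmidt \cite[Theorem 1]{S1} proved that $\cd G_S(2)\le 2$ if $S$ contains no real prime, and that $\cd G_S(2)=\infty$, $\vcd G_S(2)\le2$ otherwise. For finite $S$ he also showed that
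\[
\chi_2(G_S(2)):=\sum_{i=0}^2(-1)^i\dim H^i(G_S(2),\F_2)=-r_2 .
\]

The first groups $G_S(p)$ of cohomological dimension $2$ with $S$ finite and prime to $p$ were found by Labute \cite{L}, for $k=\Q$ and odd $p$. For odd $p$ and every $k$, Schmidt \cite{S2,S3} showed that dimension $2$ can be achieved by adding finitely many suitable primes to a given set. Labute and Min\'a\v c \cite{LM} extended this to $p=2$ when $k$ is $\Q$ or totally imaginary. Bounds for the number of added primes are given in \cite{FG} and \cite{FHL}. In all these results the new primes are selected by \v Cebotarev's theorem so as to have prescribed residue symbols. Among infinite sets, dimension $2$ is known for those of density one \cite{NSW} and for the $p$-stable sets of Ivanov \cite{I}, which have positive density (here $k$ is totally imaginary if $p=2$).

We show that for $p=2$ the primes need not be selected at all. It is enough to count them.

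\begin{itheorem}\label{main}
Let $k$ be a number field, $\varepsilon>0$ and $A\ge1$. There is a number $x_0=x_0(k,\varepsilon,A)$ with the following property. Let $x\ge x_0$ and let $S$ be any set of primes of $k$ which contains at least $x^{1/2+\varepsilon}$ finite primes of norm $\le x$ and no finite prime of norm $>x^A$.

If $S$ contains no real prime, then $\cd G_S(2)=2$. Otherwise all real primes in $S$ ramify in $k_S(2)$, and $\cd G_S(2)=\infty$, $\vcd G_S(2)=2$. In both cases
\[
\chi_2(G_S(2))=-r_2+\sum_{\fp\in S_2\smallsetminus S}[k_\fp:\Q_2].
\]
\end{itheorem}

For $k=\Q$ and large $x$ this applies, for instance, to the set of all odd primes up to $x$, and to each of its subsets with at least $x^{0.51}$ elements.

We deduce theorem \ref{main} from the next theorem. It combines the $K(\pi,1)$-property with the arithmetic form of Riemann's existence theorem (for $S\supseteq S_2$ see \cite[Theorems 2, 5, 6]{S1}). We denote the norm of an ideal $\fa$ by $|\fa|$ and put
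\[
\alpha(S)=\limsup_{x\to\infty}\frac{\log\#\{\fp\in S: |\fp|\le x\}}{\log x}.
\]
By $X_S$ we mean $\Spec(\mathcal O_{k,S})$ with the modified \'etale topology recalled in section \ref{asph}.

\begin{itheorem}\label{key}
Let $S$ be a set as in theorem \ref{main}, or a set with $\alpha(S)>1/2$. Then the comparison maps $H^i(G_S(2),M)\to H^i(X_S,M)$ are bijective for all $i$ and all discrete $2$-primary $G_S(2)$-modules $M$.

Let $T\supseteq S$, and assume in the first case that $T$ contains no finite prime of norm $>x^A$. Then the inertia groups $\mathcal T_\fp\subseteq G(k_\fp(2)|k_\fp)$ induce an isomorphism of pro-$2$-groups
\begin{equation}\label{ret}
\freeprod_{\fp\in (T\smallsetminus S)(k_S(2))}\mathcal T_\fp\ \xrightarrow{\ \sim\ }\ G(k_T(2)|k_S(2)).
\end{equation}
\end{itheorem}

For infinite sets we can also treat the full group $G_S$.

\begin{itheorem}\label{prof}
Assume that $\alpha(S)>1/2$, and let $G$ be $G_S(2)$ or $G_S$. Then $\vcd_2G=2$. Moreover, $\cd_2G=2$ if $S$ contains no real prime, and $\cd_2G=\infty$ otherwise. The inflation maps $H^i(G_S(2),M)\to H^i(G_S,M)$ are bijective for all $i$ and all discrete $2$-primary $G_S(2)$-modules $M$.
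\end{itheorem}

\noindent{\bf Remark:} Such a set may be far thinner than a set of positive density. The prime numbers of the form $a^2+b^4$ have $\alpha=3/4$ by \cite{FI}.

\medskip
One might hope that theorem \ref{main} holds as soon as $\#S$ exceeds a constant depending on $k$. This is false, and some power of $x$ is necessary.

\begin{itheorem}\label{counter}
Let $k=\Q(\theta)$ with $\theta^3=\theta+1$. Let $Q$ be any set of odd prime numbers which are inert in $k$, with $3\in Q$, and let $S=Q\cup\{(23,\theta-3)\}$. Then $G_S(2)$ has an element of order $2$. Hence $\cd G_S(2)=\infty$, although $S$ contains no real prime.
\end{itheorem}

\noindent{\bf Remark:} The number of inert primes of norm $\le x$ is asymptotic to $x^{1/3}/\log x$. So the least exponent which can replace $1/2$ in theorems \ref{main} and \ref{prof} for all number fields lies between $1/3$ and $1/2$. We have not been able to determine it.

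\medskip
The proofs have three ingredients. The first is the cup-product criterion of Labute and Min\'a\v c, which we apply to a subgroup of index $2$. The second is the computation of cup products by symbols of R\'edei's type \cite{R} (for their use in constructing mild pro-$2$-groups see \cite{G}). These symbols detect cohomology classes which vanish locally, and they also show that a given prime does not split completely in $k_S(2)$. The third is Heath-Brown's quadratic large sieve \cite{HB}, which implies that every pattern of symbols of bounded size occurs within $S$. No hypothesis on zeros of $L$-functions is used.

\section{Aspherical sets of primes}\label{asph}

This section provides the cohomological tools. Omitted coefficients are $\F_2$. We identify $H^1(k)$ with $k^\times/k^{\times2}$ and write cup products of classes as products. By the theorems of Brauer--Hasse--Noether and Tate (see \cite[Chap.\ VIII]{NSW}), the sequence
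\begin{equation}\label{cft}
0\to H^2(k)\to\bigoplus_vH^2(k_v)\xrightarrow{\sum\inv_v}\F_2\to0
\end{equation}
is exact, and $H^i(k)\cong\bigoplus_{v\text{ real}}H^i(k_v)$ for $i\ge3$.

In the modified \'etale topology of Zink (\cite{Z}, \cite[\S5]{S1}) the real primes outside $S$ count as points of $X_S$, and the fundamental group of $X_S$ is $G_S$. We write $X_S(K)$ for the corresponding object over an extension $K$ of $k$. If $S$ or $K|k$ is infinite, cohomology is defined as the direct limit. For $T\supseteq S$ there is the localization sequence
\begin{equation}\label{loc}
\cdots\to\bigoplus_{v\in T\smallsetminus S}H^i_v\to H^i(X_S)\to H^i(X_T)\to\bigoplus_{v\in T\smallsetminus S}H^{i+1}_v\to\cdots,
\end{equation}
where $H^0_v=H^1_v=0$, $H^2_v=H^1(k_v)/H^1_{nr}(k_v)$ and $H^i_v=H^{i-1}(k_v)$ for $i\ge3$. Here $H^1_{nr}(k_v)=0$ for archimedean $v$. Let $V_S$ be the group of classes in $k^\times/k^{\times2}$ which are squares at all primes in $S$ and have even valuation at all finite primes.

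\begin{lemma}\label{dim}
Assume that $S$ contains at least two finite primes. Then $H^2(X_S)\ne0$, and $H^i(X_S)\cong\bigoplus_{v\in S\text{ real}}H^i(k_v)$ for $i\ge3$. If $S$ is a finite set of finite primes, then $\dim H^2(X_S)=\#S-1+\dim V_S$.
\end{lemma}

\begin{proof}
Take the set of all primes for $T$ in (\ref{loc}), so that $H^i(X_T)=H^i(k)$. For $i\ge2$ the map $H^i(k)\to\bigoplus_{v\notin S}H^i(k_v)$ is surjective. For $i\geq3$ its kernel is the stated group. For $i=2$ the kernel is nonzero, and it has dimension $\#S-1$ in the situation of the last assertion. By class field theory, the cokernel of $H^1(k)\to\bigoplus_{v\notin S}H^2_v$ is dual to the kernel of $\prod_{v\notin S}U_v/2\to C_k/2$. Here $C_k$ is the id\`ele class group and $U_v$ is the local unit group, with $U_v=k_v^\times$ for archimedean $v$. This kernel is $V_S$.
\end{proof}

We call $S$ {\em aspherical} if $H^j(X_S(k_S(2)))=0$ for all $j\ge1$. The Hochschild--Serre spectral sequence gives comparison maps $H^i(G_S(2),M)\to H^i(X_S,M)$ for $2$-primary $M$. They are always bijective for $i\le1$ and injective for $i=2$, and they are all bijective if $S$ is aspherical. Conversely, if they are all bijective for $M=\F_2$, then $S$ is aspherical. Indeed, otherwise the first nonzero group $H^j(X_S(k_S(2)))$ with $j\ge1$ would have nonzero invariants under the pro-$2$-group $G_S(2)$, contradicting bijectivity in degree $j$ or $j+1$. This criterion may equally be tested over any subfield of $k_S(2)$ containing $k$.

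The next lemma is due to Schmidt (cf.\ \cite[\S8]{S2}). We repeat the argument in order to include real primes.

\begin{lemma}\label{enlarge}
Let $S$ be aspherical and $T\supseteq S$. If every finite prime in $T\smallsetminus S$ has an infinite decomposition group in $G_S(2)$, then $T$ is aspherical and {\rm(\ref{ret})} is an isomorphism.
\end{lemma}

\begin{proof}
Put $L=k_S(2)$ and $N=G(k_T(2)|L)$. For $v\in(T\smallsetminus S)(L)$, the field $L_v$ is the maximal unramified $2$-extension of $k_v$. Hence $H^1_{nr}(L_v)=0$ and $H^i(L_v)=H^i(\mathcal T_v)$ for all $i$; for finite $v$ both groups vanish if $i\ge2$. The cohomology of a free product in positive degrees is the limit of the direct sums of the cohomology groups of its factors (see \cite[\S2]{S1}). So the limit of (\ref{loc}) over the finite subextensions of $L|k$ shows that the second map in
\[
H^i(N)\longrightarrow H^i(X_T(L))\longrightarrow H^i\Bigl(\freeprod_v\mathcal T_v\Bigr)
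\]
is bijective for $i\ge1$. The composite is therefore bijective for $i=1$ and injective for $i=2$. A homomorphism of pro-$2$-groups with this property is an isomorphism, which gives (\ref{ret}). Now the first map is bijective for all $i$, and so $T$ is aspherical.
\end{proof}

If $S$ is an aspherical set of at least two primes, all of them finite, then $\cd G_S(2)=2$ by lemma \ref{dim}. In particular $G_S(2)$ is torsion-free. The hypothesis of lemma \ref{enlarge} then only says that no finite prime in $T\smallsetminus S$ splits completely in $k_S(2)$.

We use the following result of Labute and Min\'a\v c (\cite[Theorem 1.1]{LM}; see also \cite{F}): {\em Let $G$ be a finitely generated pro-$2$-group with $H^2(G)\ne0$. If $H^1(G)=U\oplus U'$ with $UU=0$ and $UU'=H^2(G)$, then $G$ is mild, and hence $\cd G=2$.} Here $UU'$ is the span of the products. This criterion cannot always be applied to $G_S(2)$ itself. For example, if $k=\Q$ and all primes in $S$ are $\equiv3\bmod 4$, then no nonzero class in $H^1(G_S(2))$ has square zero. We therefore need a variant.

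\begin{lemma}\label{crit}
Let $S$ be a finite set of at least two primes, all of them finite. Suppose that there are a nonzero $\kappa\in H^1(X_S)$ and subspaces $U,W\subseteq H^1(X_S)$ with
\[
\kappa W=0,\qquad UU\subseteq\kappa H^1(X_S),\qquad UW=H^2(X_S).
\]
Then $S$ is aspherical.
\end{lemma}

\begin{proof}
Let $X'\to X=X_S$ be the double covering defined by $\kappa$, let $\gamma$ be its nontrivial automorphism and let $G'\subset G_S(2)$ be the kernel of $\kappa$. We have the exact sequence
\[
\cdots\to H^i(X)\xrightarrow{\res}H^i(X')\xrightarrow{\cores}H^i(X)\xrightarrow{\ \kappa\ }H^{i+1}(X)\to\cdots.
\]
It shows that $\res(U)\res(U)=0$ and $W\subseteq\cores H^1(X')$. The space $M=\res(U)H^1(X')$ is stable under $\gamma$, and $\cores M=H^2(X)$ by the projection formula. Furthermore,
\[
\ker(\cores)=\res H^2(X)=\res\cores M=(1+\gamma)M\subseteq M .
\]
Hence $M=H^2(X')$. In particular $H^2(G')=H^2(X')\ne0$, and the quoted criterion gives $\cd G'=2$. By lemma \ref{dim}, all comparison maps $H^i(G')\to H^i(X')$ are bijective.
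\end{proof}

\section{Sums of quadratic symbols}\label{sieve}

Let $E$ be a number field of degree $n$ and discriminant $d_E$. We call a finite set $\Sigma$ of primes of $E$ {\em admissible} if it contains the archimedean primes and those above $2$, and if the $\Sigma$-class number is odd. Put $\Delta=|d_E|\prod|\fp|\ge2$, where $\fp$ runs through the finite primes in $\Sigma$. In this section all ideals are integral and prime to $\Sigma$.

For every $\fp\notin\Sigma$ choose any $\pi_\fp\in E^\times/E^{\times2}$ whose valuation is odd at $\fp$ and even at all other primes outside $\Sigma$. For $\fq\ne\fp$ let $(\fp|\fq)$ be $1$ if $\pi_\fp$ is a square at $\fq$, and $-1$ otherwise. Put $(\fp|\fp)=0$. We extend $\pi_\fn$ and $(\fn|\fm)$ to all ideals by complete multiplicativity. The {\em type} of $\fn$ is the image of $\pi_\fn$ in $\prod_{v\in\Sigma}E_v^\times/E_v^{\times2}$. There are at most $4^{\#\Sigma}\le4^n\Delta^2$ types. By Hilbert reciprocity, $(\fn|\fm)=\pm(\fm|\fn)$ with a sign depending only on the types of $\fm$ and $\fn$.

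For $M,N\ge1$ let $B(M,N)$ be the least number such that
\begin{equation}\label{defB}
\sqf_{|\fm|\le M}\Bigl|\ \sqf_{|\fn|\le N}c_\fn(\fn|\fm)\Bigr|^2\le B(M,N)\,\|c\|^2
\end{equation}
for all complex $c_\fn$. Here $\flat$ restricts a sum to squarefree ideals, and $\|c\|^2=\sum|c_\fn|^2$. For a fixed field the following estimate is due to Heath-Brown \cite{HB} ($E=\Q$) and to Goldmakher and Louvel \cite{GL}. We need polynomial dependence on $\Delta$, and therefore give a proof. Both the recursion and the cancellation of two main terms are Heath-Brown's.

\begin{proposition}\label{ls}
For every $\delta>0$ there is a constant $C=C(n,\delta)$ with $B(M,N)\le\Delta^C(MN)^\delta(M+N)$.
\end{proposition}

\begin{proof}
We write $f\preceq g$ if for every $\delta>0$ we have $|f|\le\Delta^C(MN)^\delta g$. Constants $C$ may depend on $n$, on $\delta$ and on the exponents fixed below. We use the usual bounds for the number of ideals and for divisor functions, which depend only on $n$. Transposing the matrix in (\ref{defB}) and cutting it into blocks according to types, we get $B(M,N)\preceq B(N,M)$.

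For $1\le\xi<\infty$ let $(H_\xi)$ be the assertion that $B(M,N)\preceq M+N^\xi$ for all $M,N$, and let $(H_\infty)$ be the empty assertion. We show that $(H_\xi)$ implies $(H_{\xi'})$ for every $\xi'>2-1/\xi$. The infimum $\xi_0$ of the valid exponents then satisfies $\xi_0\le2-1/\xi_0$. So $\xi_0=1$, which is the proposition.

Since $B$ increases with $M$, it suffices to prove $B(M,N)\preceq M$ for $M\ge N^{\xi'}$. We may assume that $c$ is supported on squarefree ideals of a single type with $N'/2<|\fn|\le N'$, where $N'\le N$. Put $K=\frac12N^{1/\xi}$. By $(H_\xi)$ and symmetry,
\begin{equation}\label{ind}
B(K',J)\preceq J+K'^{\,\xi}\le2N\qquad(1\le K'\le K,\ 1\le J\le N).
\end{equation}
For $\xi=\infty$ there are no such $K'$, and all sums over ideals of norm $\le K$ below are empty.

Fix a smooth function $w\ge0$ on $[0,\infty)$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Its Mellin transform $\tilde w(s)$ decays rapidly in vertical strips, and its only pole is a simple one at $s=0$. Write $\fm=\fm^\flat\mathfrak d^2$ with $\fm^\flat$ squarefree. The terms with $|\fm|\le K$ in (\ref{defB}) contribute $\preceq N\|c\|^2$. The others contribute at most
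\[
\sum_{\fn_1,\fn_2}c_{\fn_1}\bar c_{\fn_2}\Theta(\fn_1,\fn_2),\qquad
\Theta(\fn_1,\fn_2)=\sum_{\fm:\ |\fm^\flat|>K}w(|\fm|/M)\,(\fn_1\fn_2|\fm).
\]
The diagonal $\fn_1=\fn_2$ gives $\preceq M\|c\|^2$.

Now let $\fn_1\ne\fn_2$, and write $\fn_i=\fg\fl_i$ with $\fg$ the greatest common divisor. Then $|\fg|\le N'/2$. Since the types agree, the quadratic Hecke character $\chi$ belonging to $\pi_{\fl_1\fl_2}$ is trivial at $\Sigma$ and has conductor $\fl_1\fl_2\ne1$. Thus $L(s)=\sum_\fm(\fn_1\fn_2|\fm)|\fm|^{-s}$ is its $L$-function, with the Euler factors at $\Sigma$ and $\fg$ removed. It is entire and satisfies $L(s)=\Psi(s)L(1-s)$, where
\[
\Psi(s)=\bigl(|d_E|\,|\fl_1\fl_2|\bigr)^{\frac12-s}\,\frac{\Gamma_E(1-s)}{\Gamma_E(s)}\prod_{\fp\in\Sigma\text{ finite, or }\fp\mid\fg}\frac{1-\chi(\fp)|\fp|^{-s}}{1-\chi(\fp)|\fp|^{s-1}}
\]
and $\Gamma_E$ is the gamma factor of $\zeta_E$. The function $\Psi$ is holomorphic for $\Re s<1$. We have $\Psi(\frac12)=1$ and $\Psi(0)=0$, hence $L(0)=0$.

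Let $Z(s)$ be $\zeta_E(s)$ with the Euler factors at $\Sigma$ and $\fg\fl_1\fl_2$ removed, and put
\[
Q(s)=\sqf_{|\fa|\le K}(\fn_1\fn_2|\fa)|\fa|^{-s},\qquad R(s)=L(s)-Z(2s)Q(s).
\]
Then $R(s)$ is the part of the series $L(s)$ with $|\fm^\flat|>K$. Abbreviate
\[
[f]_\sigma=\frac1{2\pi i}\int_{\Re s=\sigma}\tilde w(s)M^sf(s)\,ds .
\]
We have $\Theta=[L(s)]_2-[Z(2s)Q(s)]_2$. We move the first integral to a line $\Re s=-r$ with $r\ge1$ and apply the functional equation:
\[
\Theta=[\Psi(s)R(1-s)]_{-r}+[\Psi(s)Z(2-2s)Q(1-s)]_{-r}-[Z(2s)Q(s)]_2 .
\]
On $\Re s=-r$, each Euler quotient in $\Psi$ is at most $|\fp|^{2r+1}$ in absolute value. So $|\Psi(s)|\le\Delta^C(1+|s|)^CN^{2r+1}$, while $|R(1-s)|\le\zeta(2)^nK^{1-r}$. The first term is therefore at most $\Delta^CNK\bigl(N^2/(MK)\bigr)^r$. Since $N^2/(MK)\le2N^{2-\xi'-1/\xi}$, this is $\preceq N^{-1}$ for a large fixed $r$. Its total contribution is $\preceq\|c\|^2$.

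We move the second integral to a line $\tau\in(\frac12,1)$ and the third to a line $\sigma\in(0,\frac12)$. Only the pole at $s=\frac12$ is crossed. In both cases the old integral equals the new one plus
\[
\tfrac12\,\tilde w(\tfrac12)M^{1/2}Q(\tfrac12)\operatorname{Res}_{s=1}Z(s),
\]
so these terms cancel. This holds for each summand of $Q$ separately, and hence $\tau$ may depend on $\fa$. What remains of $\Theta$ is
\begin{equation}\label{rest}
\sqf_{|\fa|\le K}(\fn_1\fn_2|\fa)\Bigl(\bigl[\Psi(s)Z(2-2s)|\fa|^{s-1}\bigr]_\tau-\bigl[Z(2s)|\fa|^{-s}\bigr]_\sigma\Bigr).
\end{equation}

Fix $\fg$ and one of the $O(\log2N)$ ranges $K'/2<|\fa|\le K'$. Put $J=N'/|\fg|\ge2$. We have to sum (\ref{rest}) against $c_{\fg\fl_1}\bar c_{\fg\fl_2}$ over all coprime $\fl_1,\fl_2$ with norms in $(J/2,J]$. We sort the $\fl_i$ according to the signs $(\fl_i|\fp)$ for $\fp\mid\fg$, which gives $\preceq1$ classes. For a pair of classes and fixed $s$, both integrands are products of a function of $\fa$, a function of $\fl_1$ and a function of $\fl_2$. For any functions $f,f_1,f_2$ bounded by $1$, M\"obius inversion and the Cauchy--Schwarz inequality give
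\begin{multline*}
\Bigl|\ \sqf_{|\fa|\le K'}f(\fa)\sum_{(\fl_1,\fl_2)=1}f_1(\fl_1)f_2(\fl_2)\,c_{\fg\fl_1}\bar c_{\fg\fl_2}(\fl_1|\fa)(\fl_2|\fa)\Bigr|\\
\le B(K',J)\sum_{\mathfrak e}\sum_{\fl:\ \mathfrak e\mid\fl}|c_{\fg\fl}|^2\preceq B(K',J)\sum_\fl|c_{\fg\fl}|^2 .
\end{multline*}
On a fixed line inside the critical strip we have the convexity bound $|\zeta_E(s)|\le\Delta^C(1+|s|)^C$. Using (\ref{ind}), we see that $\fg$ and $K'$ contribute
\[
\preceq\bigl(M^\tau J^{1-2\tau}K'^{\,\tau-1}+M^\sigma\bigr)\bigl(J+K'^{\,\xi}\bigr)\sum_\fl|c_{\fg\fl}|^2 .
\]
Take $\sigma$ close to $0$ (depending on $\delta$). The term with $M^\sigma$ then gives a factor $\preceq N\le M$. If $K'^{\,\xi}\le J$, take $\tau$ close to $1$, and the other term gives a factor $\preceq M$. Otherwise take $\tau$ close to $\frac12$, and it gives a factor
\[
\preceq M^{1/2}K'^{\,\xi-1/2}\le M^{1/2}N^{1-1/(2\xi)}\le M .
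\]
Since $\sum_\fg\sum_\fl|c_{\fg\fl}|^2\preceq\|c\|^2$, we obtain $B(M,N)\preceq M$.
\end{proof}

The familiar amplification by H\"older's inequality makes the factor $\Delta^C$ harmless.

\begin{corollary}\label{bilin}
Fix $n$, $\varepsilon>0$ and $A$. Assume that $\Delta\le x^A$. Let $P_1$ and $P_2$ be sets of at least $x^{1/2+\varepsilon}$ primes outside $\Sigma$, all of norm $\le x$, and let $|a_\fp|,|b_\fq|\le1$. Then
\[
\sum_{\fp\in P_1}\sum_{\fq\in P_2}a_\fp b_\fq(\fp|\fq)=o(\#P_1\,\#P_2)
\]
as $x\to\infty$, uniformly in all data other than $n$, $\varepsilon$ and $A$.
\end{corollary}

\begin{proof}
Let $t$ be the absolute value of the sum divided by $\#P_1\#P_2$, let $m\ge1$, and let $\mathbb E$ denote an average. For suitable $a'_\fp$ of absolute value $1$ we have
\[
t^m\le\mathbb E_\fp\bigl|\mathbb E_\fq b_\fq(\fp|\fq)\bigr|^m\le\mathbb E_{\fq_1,\dots,\fq_m}\bigl|\mathbb E_\fp a'_\fp(\fp|\fq_1\cdots\fq_m)\bigr| .
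\]
A second application of H\"older's inequality gives
\[
t^{2m^2}\le\mathbb E_{\fq_1,\dots,\fq_m}\bigl|\mathbb E_{\fp_1,\dots,\fp_m}a'_{\fp_1}\cdots a'_{\fp_m}(\fp_1\cdots\fp_m|\fq_1\cdots\fq_m)\bigr|^2 .
\]
Tuples with a repeated prime contribute $o(1)$. By proposition \ref{ls} with $\delta=\varepsilon/2$, the rest is at most
\[
m!^2\,B(x^m,x^m)\,(\#P_1\#P_2)^{-m}\le2\,m!^2\,x^{AC-m\varepsilon}.
\]
The constant $C$ does not depend on $m$, so we may fix $m>AC/\varepsilon$.
\end{proof}

\section{Proof of theorem \ref{key}}

The main work lies in the following proposition.

\begin{proposition}\label{core}
Let $k$, $\varepsilon>0$ and $A\ge1$ be given, and let $x$ be sufficiently large. Let $P$ be a set of at least $x^{1/2+\varepsilon}$ finite primes of norm $\le x$.
\begin{description}
\item{\rm(i)} $P$ has an aspherical subset with at least $x^{1/2+\varepsilon/2}$ elements.
\item{\rm(ii)} No finite prime outside $P$ of norm $\le x^A$ splits completely in $k_P(2)$.
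\end{description}
\end{proposition}

\begin{proof}
Let $D$ be either empty or a set consisting of one prime which violates (ii). We prove (i) and $D=\varnothing$ at the same time. `Bounded' means bounded in terms of $k$, $\varepsilon$ and $A$.

\medskip\noindent{\em Step 1: the group $V$.} Let $\Sigma$ be the union of $D$ and a fixed admissible set for $k$, and choose elements $\pi_\fp$ as in section \ref{sieve}. Shrinking $P$ by a bounded factor, we may assume that $P\cap\Sigma=\varnothing$ and that all primes in $P$ have the same type. Let $V\supseteq V_P$ be the group of classes in $k^\times/k^{\times2}$ which are squares at $P$ and have even valuation at all finite primes outside $D$. Its elements are represented by $\Sigma$-units, so its order is bounded.

By Hilbert reciprocity, a $\Sigma$-unit $u$ is a square at $\fp\notin\Sigma$ if and only if $\prod_{v\in\Sigma}(u,\pi_\fp)_v=1$. This depends only on the type of $\fp$. Hence $V_{P_0}=V_P$ for every nonempty $P_0\subseteq P$.

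If $D=\{\mathfrak t\}$, then $\mathfrak t$ splits in every quadratic extension unramified outside $P$. By class field theory, the id\`ele given by a uniformizer at $\mathfrak t$ is the product of some $u\in k^\times$, a square and an element of $\prod_{v\notin P}U_v$. Then $u\in V\smallsetminus V_P$. So $D=\varnothing$ will follow once we know that $V=V_P$.

\medskip\noindent{\em Step 2: a homomorphism $\lambda:H^2(G_P(2))\to V^\vee$.} We imitate Tate's construction of the global duality pairing. For each prime $v$ fix a decomposition group $G_v$ in the absolute Galois group $G_k$, with inertia group $I_v$. For $v\notin P$ the map $G_v\to G_P(2)$ factors through a group $\bar G_v$ with $H^2(\bar G_v)=0$. Namely, $\bar G_v=1$ if $v$ is archimedean or in $D$, and $\bar G_v=G_v/I_v$ otherwise.

Let $c$ be a $2$-cocycle on $G_P(2)$, and view $u\in V$ as a homomorphism $G_k\to\F_2$. For $v\notin P$ write $c|_{G_v}=df_v$ with a cochain $f_v$ on $\bar G_v$. For $v\in P$ we have $u|_{G_v}=0$, and we put $f_v=0$. The class of $c\cup u$ in $H^3(k)$ vanishes at the real primes. Hence $c\cup u=dh$ for a $2$-cochain $h$ on $G_k$. For every $v$, the cochain $h|_{G_v}+f_v\cup u$ is a cocycle, and we set
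\[
\lambda(c)(u)=\sum_v\inv_v\bigl(h|_{G_v}+f_v\cup u\bigr).
\]
Almost all of these cocycles are inflated from $G_v/I_v$, so the sum is finite. It is independent of $h$ by (\ref{cft}). It is independent of the $f_v$, because $u$ has even valuation at the finite primes $v\notin D$ and so is orthogonal to the unramified characters. If $c=df$, we may take $h=f\cup u$ and $f_v=f|_{G_v}$ for $v\notin P$, and the sum vanishes. It is clearly additive in $c$ and in $u$. Thus $\lambda$ is well defined.

\medskip\noindent{\em Step 3: the value of $\lambda$ on cup products.} Fix $\fr\in P$. For $\fp\in P\smallsetminus\{\fr\}$ let $\psi_\fp\in H^1(G_P(2))$ be the character belonging to $\pi_\fp\pi_\fr$. It is trivial at $\Sigma$ and ramified exactly at $\fp$ and $\fr$. For $u\in V$ the class $\psi_\fp u$ vanishes locally everywhere, hence globally. So there is a continuous function $\phi=\phi_{\fp,u}:G_k\to\F_2$ with
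\begin{equation}\label{phi}
\phi(gg')=\phi(g)+\phi(g')+\psi_\fp(g)u(g').
\end{equation}
For $v\notin\Sigma$ its restriction to $I_v$ is a homomorphism, and it is trivial for almost all $v$. Adding the characters belonging to $\pi_v$ for the remaining $v$, we achieve $\phi(I_v)=0$ for all $v\notin\Sigma$. Then $\phi|_{G_v}$ factors through $G_v/I_v$ for these $v$, and it is a homomorphism if $v\in P$.

For $c=\psi_\fq\cup\psi_\fp$ we take $h=\psi_\fq\cup\phi$, and $f_v=0$ for $v\in\Sigma$. The local cocycles vanish at $\Sigma$, and they are inflated from $G_v/I_v$ at all other primes except $\fq$ and $\fr$. At these two primes we have the product of a ramified and an unramified character. Therefore
\begin{equation}\label{redei}
\lambda(\psi_\fp\psi_\fq)(u)=\phi_{\fp,u}(\Frob_\fq)+\phi_{\fp,u}(\Frob_\fr),
\end{equation}
where $\Frob_v$ is taken in $G_v$.

Choose $P'\subseteq P\smallsetminus\{\fr\}$, with $\#P/\#P'$ bounded, such that neither $\psi_\fp|_{G_\fr}$ nor $b=\lambda(\psi_\fp^2)$ depends on $\fp\in P'$. Then $\nu=\inv_\fr(\psi_\fp\psi_\fq)$ is the same for all $\fp,\fq\in P'$, distinct or not. For distinct $\fp,\fq\in P'$ put
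\[
s(\fp,\fq)=\bigl(\psi_\fp(\Frob_\fq),\ \lambda(\psi_\fp\psi_\fq)\bigr)\ \in\ Y:=\F_2\times V^\vee .
\]

\medskip\noindent{\em Step 4: equidistribution.} We claim that for every nontrivial character $\omega:Y\to\{\pm1\}$ and all coefficients with $|a_\fp|,|a'_\fq|\le1$,
\begin{equation}\label{equi}
\sum_{\fp,\fq\in P',\ \fp\ne\fq}a_\fp a'_\fq\,\omega(s(\fp,\fq))=o\bigl((\#P')^2\bigr).
\end{equation}
Let $\omega$ correspond to $(j,u)\in\F_2\times V$. If $u$ is trivial, then $\omega(s(\fp,\fq))=(\fp|\fq)(\fr|\fq)$, and we apply corollary \ref{bilin} to $k$, with $\varepsilon/2$ in place of $\varepsilon$.

Otherwise let $E=k(\sqrt u)$. All primes in $P$ split in $E$. By (\ref{phi}), the restriction $\beta_\fp$ of $\phi_{\fp,u}+j\psi_\fp$ to $G_E$ is a homomorphism, and
\[
\beta_\fp(\gamma g\gamma^{-1})=\beta_\fp(g)+u(\gamma)\psi_\fp(g)\qquad(g\in G_E,\ \gamma\in G_k).
\]
Hence, apart from primes above $\Sigma\cup\{\fr\}$, the character $\beta_\fp$ ramifies at exactly one prime $\mathfrak P$ of $E$, and $\mathfrak P$ lies above $\fp$.

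We need an admissible set for $E$. Since $E\subseteq k_\Sigma(2)$, we have $|d_E|\le x^{O(1)}$. By Kummer theory $G_\Sigma(2)$ has $\#\Sigma$ generators. So its subgroups of index $2$ have fewer than $2\#\Sigma$ generators, and the $2$-rank of the class group of $E$ is bounded. By Minkowski's bound, the class group modulo squares is generated by a bounded number of primes of norm $\le|d_E|^{1/2}$. Together with the primes above $\Sigma\cup\{\fr\}$, they form an admissible set with $\Delta\le x^{O(1)}$. We discard the boundedly many primes of $P'$ below this set.

Now choose $\pi_{\mathfrak P}$ to be the Kummer generator of $\beta_\fp$, and let $\mathfrak Q$ be the prime of $E$ determined by $G_\fq\subset G_E$. By (\ref{redei}), $\omega(s(\fp,\fq))=\pm(\mathfrak P|\mathfrak Q)$ with a sign depending only on $\fp$. As $|\mathfrak P|,|\mathfrak Q|\le x$, corollary \ref{bilin} for $E$ proves (\ref{equi}).

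Let $m$ be bounded, and prescribe values $s_{ij}=(\ell_{ij},y_{ij})\in Y$ for $1\le i<j\le m$. Then the number of tuples $(\fp_1,\dots,\fp_m)$ of distinct primes in $P'$ with $s(\fp_i,\fp_j)=s_{ij}$ for all $i<j$ is
\begin{equation}\label{count}
\bigl((\#Y)^{-m(m-1)/2}+o(1)\bigr)(\#P')^m .
\end{equation}
To see this, express each condition by the characters of $Y$. The trivial characters give the main term. In any other term the character at some pair $(i,j)$ is nontrivial. After fixing the primes other than $\fp_i$ and $\fp_j$, that term is a sum of the form (\ref{equi}).

\medskip\noindent{\em Step 5: choice of a pattern.} Let $z_1,\dots,z_d$ be a basis of $V^\vee$ and put $n=11+d$. For primes $\fp_1,\dots,\fp_n$ with symbols $s_{ij}$, write $\psi_i=\psi_{\fp_i}$ and
\[
\Phi=(\inv_{\fp_1},\dots,\inv_{\fp_n},\lambda):H^2(G_P(2))\longrightarrow\F_2^n\oplus V^\vee .
\]
Let $e_1,\dots,e_n$ be the standard basis of $\F_2^n$, and let $H$ be the subspace spanned by $V^\vee$ and all $e_i+e_j$. The invariants of $\psi_i\psi_j$ vanish outside $\{\fp_i,\fp_j,\fr\}$ and have sum zero. Hence
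\[
\Phi(\psi_i^2)=\nu e_i+b,\qquad\Phi(\psi_i\psi_j)=\nu e_i+\ell_{ij}(e_i+e_j)+y_{ij}\quad(i<j).
\]
Put $\kappa_0=\psi_1+\psi_2$, $\kappa_1=\psi_3+\psi_4$ and $\kappa_2=\psi_5+\psi_6$. For $i<j\le6$ we prescribe $\ell_{13}=\ell_{24}=\ell_{15}=\ell_{16}=1$, and we let all other $\ell_{ij}$ and all $y_{ij}$ be zero. Then
\begin{equation}\label{inner}
\begin{aligned}
\Phi(\kappa_0^2)&=\nu(e_1+e_2),&\qquad\Phi(\kappa_0\kappa_1)&=e_1+e_2+e_3+e_4,\\
\Phi(\kappa_1^2)&=\nu(e_3+e_4),&\Phi(\kappa_0\kappa_2)&=e_5+e_6,\\
\Phi(\kappa_2^2)&=\nu(e_5+e_6),&\Phi(\kappa_1\kappa_2)&=0 .
\end{aligned}
\end{equation}
The products of $\psi_1$ with $\kappa_0,\kappa_1,\kappa_2$ have the images $b$, $e_1+e_3$, $e_5+e_6$. Those of $\psi_2$ have the images $\nu(e_1+e_2)+b$, $e_2+e_4$, $0$.

Let $j\ge7$ and $i\in\{1,3,5\}$. By the choice of $s_{ij}$ and $s_{i+1,j}$ we can make $\Phi((\psi_i+\psi_{i+1})\psi_j)$ equal to any element of the span of $e_i+e_j$, $e_{i+1}+e_j$ and $V^\vee$. These choices are independent of each other. Put $w_8=\psi_2+\psi_8$, and $w_j=\psi_1+\psi_j$ for the other $j\ge7$. We can therefore arrange that $\Phi(\kappa_0w_j)=0$ for $7\le j\le n$, and that the remaining products are as follows ($1\le t\le d$):
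\[
\begin{array}{c|cccccc}
j&7&8&9&10&11&11+t\\\hline
\Phi(\kappa_1w_j)&e_1+e_7&e_2+e_8&e_1+e_9&e_1+e_3&e_1+e_4&e_1+e_{11+t}\\
\Phi(\kappa_2w_j)&e_5+e_7&e_5+e_8&e_6+e_9&e_5+e_{10}&e_5+e_{11}&z_t
\end{array}
\]
The entries $e_i+e_j$ of this table are the edges of a connected graph on $\{1,\dots,n\}$. So the table spans $H$.

Finally, we add an index $n+1$, with $\ell_{1,n+1}=1$ and all its other symbols zero. By (\ref{count}) with $m=n+1$, there is a set $P_0=\{\fp_1,\dots,\fp_n\}$ with the prescribed symbols which admits at least $x^{1/2+\varepsilon/2}$ choices of $\fp_{n+1}$. Each of these satisfies $\kappa_0(\Frob_{\fp_{n+1}})=1$.

\medskip\noindent{\em Step 6: conclusion.} The characters $\kappa_i$ and $w_j$ are unramified at $\fr$, so they lie in $H^1(G_{P_0}(2))$. By (\ref{cft}), the composite of inflation and $\Phi$ maps $H^2(G_{P_0}(2))$ into $H$. By the table, it maps onto $H$. Lemma \ref{dim} and step 1 now give
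\[
n-1+\dim V\le\dim H^2(G_{P_0}(2))\le\dim H^2(X_{P_0})=n-1+\dim V_P .
\]
Hence $V=V_P$, which proves (ii). Moreover, equality holds throughout, so that $\Phi$ identifies $H^2(X_{P_0})=H^2(G_{P_0}(2))$ with $H$. From (\ref{inner}) we read off
\[
\kappa_1\kappa_2=0,\qquad\kappa_1^2=\nu\,\kappa_0(\kappa_0+\kappa_1),\qquad\kappa_2^2=\nu\,\kappa_0\kappa_2 .
\]
So lemma \ref{crit} applies with $\kappa=\kappa_0$, $U=\langle\kappa_1,\kappa_2\rangle$ and $W=\langle w_7,\dots,w_n\rangle$, and $P_0$ is aspherical. By lemma \ref{enlarge} it stays aspherical when we add all the primes $\fp_{n+1}$ found above. This proves (i).
\end{proof}

We can now prove theorem \ref{key}. Let $S$ be as in theorem \ref{main}. By proposition \ref{core}(i), it contains an aspherical set $P^*$ of at least $x^{1/2+\varepsilon/2}$ finite primes of norm $\le x$. Apply part (ii) to $P^*$ and $\varepsilon/2$. Since $G_{P^*}(2)$ is torsion-free, every finite prime outside $P^*$ of norm $\le x^A$ has an infinite decomposition group in $G_{P^*}(2)$, and hence in $G_S(2)$. Lemma \ref{enlarge} for $P^*\subseteq S$ shows that $S$ is aspherical. The same lemma for $S\subseteq T$ gives (\ref{ret}).

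Now let $\alpha(S)>1/2$, and let $S_{\le x}$ be obtained from $S$ by removing the finite primes of norm $>x$. For some $\varepsilon>0$ and arbitrarily large $x$, the set $S_{\le x}$ is of the kind just treated, with $A=1$. Passing to the limit over these $x$, we see that $S$ is aspherical and that every finite prime outside $S$ has an infinite decomposition group in $G_S(2)$. Lemma \ref{enlarge} gives (\ref{ret}) for every $T$. \qed

\section{Proofs of the remaining statements}

We begin with theorem \ref{main} and the part of theorem \ref{prof} which concerns $G_S(2)$. In both cases $S$ is aspherical. Hence $H^i(G(k_S(2)|K))=H^i(X_S(K))$ for every finite extension $K$ of $k$ in $k_S(2)$. By lemma \ref{dim}, $G(k_S(2)|K)$ has cohomological dimension $2$ if $S(K)$ contains no real prime, and $\infty$ otherwise. Apply (\ref{ret}) to the pair formed by the set of finite primes in $S$ and $S$ itself. It shows that every real prime in $S$ ramifies in $k_S(2)$. So all of them become complex in a finite Galois subextension $k_1|k$, and $\vcd G_S(2)=2$. If $S$ contains no real prime, we put $k_1=k$.

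For the Euler characteristic let $T=S\cup S_2$. For large $x$ this set also satisfies the hypothesis of theorem \ref{main}. The map $H^3(X_S)\to H^3(X_T)$ is bijective by lemma \ref{dim}, so (\ref{loc}) gives
\[
\chi_2(G_S(2))-\chi_2(G_T(2))=\sum_{\fp\in S_2\smallsetminus S}(\dim H^2_\fp-\dim H^3_\fp)=\sum_{\fp\in S_2\smallsetminus S}[k_\fp:\Q_2].
\]
Since $\chi_2(G_T(2))=-r_2$ by \cite[Theorem 1]{S1}, theorem \ref{main} follows. \qed

\bigskip
Next we treat the group $G_S$ in theorem \ref{prof}. The difficulty is that the condition $\alpha(S)>1/2$ may be lost in finite extensions.

Let $X=X_S(k_1)$ and $\tilde X=X_S(k_S)$. We have $H^3(X,M)=0$ for every finite $\F_2[G(k_S|k_1)]$-module $M$. Indeed, over a suitable covering of odd degree $M$ is a successive extension of trivial modules, and lemma \ref{dim} applies. Call a finite $\F_2[G_S]$-module $M$ {\em good} if the map
\[
H^2(X,M)\longrightarrow H^2(\tilde X,M)=H^2(\tilde X)\otimes M
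\]
is zero. The target is exact in $M$ and the source is right exact. So submodules and quotients of good modules are good. By Shapiro's lemma, the permutation module on the $k$-embeddings of a finite subextension $K$ of $k_S|k$ is good if and only if $H^2(X_S(k_1K))\to H^2(\tilde X)$ is zero.

Let $L|k$ be a finite Galois subextension of $k_S|k$ with group $\Gamma$. Call $g\in\Gamma$ {\em frequent} if the primes in $S$ which are unramified in $L$ and have $g$ in their Frobenius class form a set with $\alpha>1/2$. Frequent elements exist, and they lift to frequent elements for every larger $L$. Let $g_0$ generate the odd part of $\langle g\rangle$. If $g$ is frequent, then $\alpha(S(L^g))>1/2$, so $S(L^g)$ is aspherical. The field $k_1L^{g_0}$ is a $2$-extension of $L^g$ unramified outside $S$. This proves:
\begin{equation}\label{good}
\parbox{0.82\textwidth}{\em If $g$ is frequent and $\Omega$ is a transitive $\Gamma$-set on which $g_0$ has a fixed point, then $\F_2[\Omega]$ is good.}
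\end{equation}

Let $O(\Gamma)$ be the largest normal subgroup of $\Gamma$ of odd order. We claim that $\F_2[\Gamma/O(\Gamma)]$ is good. Fix a frequent $g$, and put $I=\F_2[\Gamma/\langle g\rangle]$ and $m=\dim I$. Choose $2m$ primes of $L$ with Frobenius element $g$, above distinct primes in $S$ unramified in $L$. We may assume that their restrictions to $L^g$ lie outside an admissible set and have the same type. Grouping them in pairs, we get $m$ quadratic characters of $L^g$, each ramified exactly at one pair.

By Shapiro's lemma these characters define cocycles $c_1,\dots,c_m:G_S\to I$. The components of $c_i|_{G(k_S|L)}$ are the conjugates of the $i$-th character. These $m^2$ characters of $L$ have nonempty and pairwise disjoint ramification sets. So $(c_1,\dots,c_m)$ maps $G(k_S|L)$ onto $I^m$. Let $\gamma\in G_S$ act on the $i$-th factor of $I^m$ by $z\mapsto\gamma z+c_i(\gamma)$. Then
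\[
\Omega=\Gamma/\langle g_0\rangle\times I^m
\]
is a transitive $G_S$-set. Lift $g$ to a frequent element $g'$ of a larger finite quotient of $G_S$ which acts on $\Omega$. The odd part of $\langle g'\rangle$ acts affinely on the fibre $I^m$ over the trivial coset, and so it has a fixed point. By (\ref{good}), the module of $\F_2$-valued functions on $\Omega$ is good.

On each factor $I$, the affine functions modulo the constants form a module isomorphic to $I^\vee\cong I$. Hence the subquotient $\F_2[\Gamma/\langle g_0\rangle]\otimes I^{\otimes m}$ is good. It is the permutation module on $\Gamma/\langle g_0\rangle\times(\Gamma/\langle g\rangle)^m$. This set has a point with stabilizer $\langle g_0\rangle\cap\bigcap_{\gamma}\gamma\langle g\rangle\gamma^{-1}$. The stabilizer is the odd part of a cyclic normal subgroup, so it lies in $O(\Gamma)$. The claim follows.

Let $F$ be the union of the directed family of fields $L^{O(\Gamma)}$. It is Galois over $k$, it contains $k_S(2)$, and $G(k_S|F)$ has odd order. The map $H^2(X_S(F))\to H^2(\tilde X)$ is therefore injective, and it is zero by the claim. Also $H^1(X_S(F))=0$, and the groups in degrees $\ge3$ vanish by lemma \ref{dim}. We obtain
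\[
H^i(G(k_S|K),M)\cong H^i(G(F|K),M)\cong H^i(X_S(K),M)
\]
for $K\in\{k,k_1\}$, all $i$ and all discrete $2$-primary $G(F|K)$-modules $M$. For $K=k$, together with theorem \ref{key}, this gives the assertion on inflation. For $K=k_1$ it gives $\cd_2G(F|k_1)=2$. The groups $G(F|k_1)$ and $G(k_S|k_1)$ have isomorphic $2$-Sylow subgroups, so $\cd_2G(k_S|k_1)=2$. Finally, a real prime in $S$ yields an involution in $G_S$. This proves theorem \ref{prof}. \qed

\bigskip
It remains to prove theorem \ref{counter}. The idea is to show that a Galois group with restricted ramification is unchanged under an extension of the base field. Such stability, for $p$-extensions of the base, is also the basis of Ozaki's construction \cite{O}.

The field $k=\Q(\theta)$ has discriminant $-23$, class number $1$ and one real prime. From $X^3-X-1\equiv(X-10)^2(X-3)\bmod23$ we get $(23)=\fl^2\fl'$ with $\fl=(23,\theta-10)$ and $\fl'=(23,\theta-3)$. The unit $-1$ is a nonsquare at $\fl$ and at $\fl'$. The unit $\theta$ is a nonsquare at $\fl$ and a square at $\fl'$. So the ray class group modulo $\fl\fl'$ has odd order, and $k$ has no quadratic extension unramified outside $\{\fl,\fl'\}$.

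Let $R=Q\cup\{23\}$, and suppose that $k(\sqrt a)\subseteq k_R(2)$. Multiply $a$ by $(-1)^{(q-1)/2}q$ for each $q\in Q$ which ramifies in $k(\sqrt a)$. If the result is negative at the real prime, multiply it by $-23$. Its square root then generates an extension unramified outside $\{\fl,\fl'\}$, so it is a square. Thus
\begin{equation}\label{rational}
k(\sqrt a)\subseteq k_R(2)\quad\Longrightarrow\quad a\in\Q^\times k^{\times2}.
\end{equation}

Put $F=\Q_R(2)$. We claim that $k_R(2)=kF$. The permutation module over $\F_2$ on the three embeddings of $k$ decomposes as $\F_2\oplus M$. By Shapiro's lemma,
\[
H^1(k)=H^1(\Q)\oplus H^1(\Q,M),\qquad H^1(kF)=H^1(F)\oplus H^1(F,M),
\]
where the first projections are the norm maps. Since $[kF:F]=3$, we have $M^{G_F}=0$, and hence $H^1(\Q,M)\cong H^1(F,M)^{G(F|\Q)}$.

Let $a'\in H^1(G(k_R(2)|kF))\subseteq H^1(kF)$. Its norm to $F$ is totally positive. A square root of the norm lies in the normal closure of $kF(\sqrt{a'})$ over $F$, which is unramified at the finite primes outside $R$. So the norm is a square in $F$, and $a'\in H^1(F,M)$. If $k_R(2)\ne kF$, there is such an $a'\ne0$ which is fixed by the pro-$2$-group $G(kF|k)=G(F|\Q)$. It comes from a nonzero $a\in H^1(\Q,M)$ with $k(\sqrt a)\subseteq k_R(2)$. This contradicts (\ref{rational}) and proves the claim.

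We conclude that $G(k_R(2)|k)=G(F|\Q)$. Let $\tau$ generate an inertia group of $23$ in $G(F|\Q)$. Since $\fl$ has ramification index $2$ over $\Q$, its inertia groups are the conjugates of $\langle\tau^2\rangle$. The set $S$ consists of all primes above $R$ except $\fl$. So $G_S(2)$ is the quotient of $G(F|\Q)$ by the closed normal subgroup generated by $\tau^2$. Finally, $\sqrt{69}\in F$ because $3\in Q$. The corresponding quadratic character is trivial on this normal subgroup and nontrivial on $\tau$. Hence the image of $\tau$ in $G_S(2)$ has order $2$. \qed

\section{Closing Remarks}

\noindent\underline{1. {\em The exponent}}

\medskip\noindent
Corollary \ref{bilin} is false for exponents below $1/2$. The prime numbers $q\equiv3\bmod4$ give about $x^{1/2}/\log x$ primes of $\Q(i)$ of norm $\le x$, and each is a square modulo all the others. So the gap between $1/3$ and $1/2$ cannot be closed by improving that estimate for general fields. Theorem \ref{counter} uses primes of degree $3$. We do not know whether a lower bound on $\#S$ alone suffices for $k=\Q$.

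\bigskip\noindent\underline{2. {\em The bound $x^A$}}

\medskip\noindent
This bound is used only to exclude primes which split completely in $k_{P^*}(2)$. Since that extension is infinite, such primes have density zero. By lemma \ref{enlarge}, any other primes may be added to $S$, whatever their size, without losing asphericity. We do not know whether the bound can be dropped altogether.

\bigskip\noindent\underline{3. {\em Local extensions}}

\medskip\noindent
Let $S$ be as in theorem \ref{key} and let $\fp\in S$ be finite. After increasing $x_0$, the proof of that theorem applies to $S\smallsetminus\{\fp\}$. So $\fp$ has an infinite decomposition group in $G_{S\smallsetminus\{\fp\}}(2)$, and $\mathcal T_\fp$ injects into $G_S(2)$ by (\ref{ret}). Hence $k_S(2)$ realizes the maximal $2$-extension of $k_\fp$.

\end{document}
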